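# Large Finite Subgroups of Cremona Groups and Stabilized del Pezzo Fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite subgroup of the Cremona group $\mathrm{Cr}_n(\mathbf C)$ of rank at least $n-1$ is conjugate to a diagonal group, provided that its order has no prime factor below a bound depending on $n$. For $n\ge5$ this fails in rank $n-2$, for every prime. We also prove that a rationally connected $n$-fold is rational if $(\mathbf Z/p)^{n-1}$ acts faithfully on it by birational maps for infinitely many primes $p$. The proofs use a form of birational rigidity that survives multiplication by $\mathbf P^m$. The method also shows that $Y\times\mathbf P^m$ is irrational for every del Pezzo fibration $Y\to\mathbf P^1$ of degree at most 4 with full monodromy and, in terms of $m$, sufficiently many nodal fibres.

## Introduction

The ground field is $\mathbf C$ unless another field of characteristic zero is named. Let $X$ be a rationally connected variety of dimension $n$ and let $G\subset\mathrm{Bir}(X)$ be a finite group. We ask when $G$ comes from linear transformations.

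On surfaces, large primes force linearity. By work going back to Kantor, a plane Cremona transformation of prime order $p\ge7$ is conjugate to a linear one [dF], [BB]. D.-Q. Zhang [Z] proved a biregular counterpart, with $p\ge5$, for Gorenstein del Pezzo surfaces of Picard number 1. He also showed that if one such prime occurs as the order of an automorphism, then all of them do.

Now let $n$ be arbitrary and $p$ large in terms of $n$. Prokhorov and Shramov [PS], together with Birkar [B2], showed that finite $p$-subgroups of $\mathrm{Bir}(X)$ are abelian of rank at most $n$. J. Xu [X] proved that rank $n$ forces $X$ to be rational; see also Moraga [M]. Xu asked whether these $p$-groups always lie in a torus of $\mathrm{Bir}(X)$.

In rank $n$ the equivariant minimal model program suffices. In rank $n-1$ it leads to products of conic bundles with projective spaces, and the discriminants can be arbitrarily large (Example 1.1). To exclude such actions from the Cremona group, one has to prove that all these products are irrational. Results on very general members do not suffice.

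The *rank* of $G$ is its least number of generators. We call $G$ *diagonalizable* if $\mathbf C(X)=\mathbf C(x_1,\dots,x_n)$, where $G$ multiplies each $x_i$ by a character. The *birational degree* of a variety is the least degree of a projective variety birational to it over its ground field. Our results are as follows.

**Theorem A.** *Given $n$ and $c$, there is a number $p_0(n,c)$ for which (1) and (2) hold.*

(1) *Let $X$ be rationally connected, of dimension $n$ and birational degree at most $c$. Let $G\subset\mathrm{Bir}(X)$ be a finite group of rank at least $n-1$ such that all prime factors of $|G|$ exceed $p_0(n,c)$. Then $G$ is diagonalizable.*

(2) *For a prime $p>p_0(n,1)$, the subgroups $(\mathbf Z/p)^{n-1}$ of $\mathrm{Cr}_n(\mathbf C)$ form a single conjugacy class.*

(3) *For every $n\ge5$ and every prime $p$, some subgroup $(\mathbf Z/p)^{n-2}$ of $\mathrm{Cr}_n(\mathbf C)$ lies in no algebraic torus. In particular, it is not diagonalizable.*

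**Theorem B.** *For $X$ as in Theorem A (1), the following conditions are equivalent:*

(1) *$X$ is rational;*

(2) *$\mathrm{Bir}(X)$ contains $(\mathbf Z/p)^{n-1}$ for one prime $p>p_0(n,c)$;*

(3) *$\mathrm{Bir}(X)$ contains $(\mathbf Z/p)^{n}$ for every prime $p$.*

**Theorem C.** *For every $m\ge0$ there is a number $r(m)$ with the following property. Let $Y\to\mathbf P^1$ be a morphism from a smooth projective threefold whose general fibre is a del Pezzo surface of degree at most 4. Assume that the monodromy on its Picard lattice is the whole Weyl group, and that at least $r(m)$ fibres have one ordinary double point as their only singularity. Then:*

(1) *$Y\times\mathbf P^m$ is not birational to a Fano variety with terminal singularities. In particular, it is irrational.*

(2) *Every birational automorphism of $Y\times\mathbf P^m$ preserves the fibration over $\mathbf P^1$.*

**Remark D.** (1) For the Cremona group, Theorem A answers Xu's question on tori positively in rank $n-1$, and negatively in rank $n-2$ when $n\ge5$. Theorem B lowers the rank in his rationality criterion by one. The dependence on $c$ cannot be removed (Example 1.1). For terminal Fano varieties, $c$ is bounded in terms of $n$ [B2].

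(2) For $m=0$, results like Theorem C are due to Alexeev [A] and Pukhlikov [Pu]. For conic bundles see Sarkisov [S] and the recent proof of Shokurov's conjecture [CKPZ]. Stable irrationality is known for very general members of many families of del Pezzo fibrations [HT], [KO]. The product of any smooth cubic threefold with $\mathbf P^1$ is irrational [GX]. Theorem C allows every $m$ and needs no very general choice. There are stably rational fibrations of degree 4 with smaller monodromy [BCSS], [TZ].

(3) Our constants are ineffective. Since $r(m)$ depends on $m$, Theorem C does not prove that any one $Y$ is stably irrational. We do not treat single elements of large prime order when $n\ge3$.

(4) The variation of log models in Theorem 2.1 is modelled on Hacon and McKernan's Sarkisov program [HM]. Birkar's theorem was used to bound Sarkisov links in [BLZ]. Split fibres were introduced by Skorobogatov [Sk], and the extension class in Theorem 2.3 comes from the descent theory of Colliot-Thélène and Sansuc [CS]. Lemma 2.7 is a variant of Xu's argument. Example 1.2 adapts Popov's construction of non-linearizable tori [Po].

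## Section 1. Examples

**Example 1.1.** Let $Y\dashrightarrow T=\mathbf P^1\times\mathbf P^1$ be the conic bundle of the quaternion algebra
$$\Big(\frac{s^p-1}{s^p+1},\ \frac{t^p-1}{t^p+1}\Big).$$
Its ramification divisor $\Delta$ consists of $2p$ fibres of each ruling, so $K_T+\Delta/p\sim_{\mathbf Q}0$. For $n\ge3$, the group $(\mathbf Z/p)^{n-1}$ acts faithfully on the rationally connected variety $Y\times\mathbf P^{n-3}$. By Theorem 2.2 below, this variety is irrational once $p$ is large in terms of $n$. Thus $p_0$ must depend on $c$.

**Example 1.2.** Let $p$ be any prime and let $Y$ be the threefold
$$y^2-(1-t^{6p})z^2=x^3-3x+2t^{3p}.$$
The cubic on the right is irreducible, and its discriminant $108(1-t^{6p})$ has $6p$ simple roots. By [BCSS], $Y$ is irrational and stably rational. By [SB], $Y\times\mathbf P^2$ is rational.

Put $a=n-3\ge2$ and $X=Y\times\mathbf A^a$, a rational $n$-fold. Let $G=\mu_p\times G_0$, where $\mu_p$ scales $t$ and $G_0=\mu_p^a$ scales the coordinates $x_1,\dots,x_a$ of $\mathbf A^a$. The following claim proves Theorem A (3).

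**Claim 1.2.1.** *$G\cong(\mathbf Z/p)^{n-2}$ lies in no algebraic torus of $\mathrm{Bir}(X)$.*

Such a torus would have dimension at least $n-2$. Its field of invariants would be unirational of transcendence degree at most 2, hence rational. The field $\mathbf C(X)$ is generated over it by algebraically independent semi-invariants, so $G$ would be diagonalizable. It therefore suffices to show that $G_0$ is not diagonalizable.

Suppose it is, and let $\overline Y$ be a projective model of $Y$. Resolve a $G_0$-equivariant birational map $\mathbf P^n\dashrightarrow\overline Y\times\mathbf P^a$ by blow-ups $W_l\to\dots\to W_0=\mathbf P^n$ with smooth invariant centres. The group $G_0$ acts faithfully on the normal spaces to its fixed locus. Hence all fixed components have dimension at most 3.

Those of dimension 3 are ruled, by induction on $i$. On $W_0$ they are linear spaces. A new fixed component on $W_{i+1}$ is the projectivization of an eigenbundle over a fixed component $C$ of the centre. If the eigenbundle has rank at least 2, the new component is ruled. Otherwise it is isomorphic to $C$, which is then a three-dimensional fixed component on $W_i$.

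Consider the monomial valuation of $\mathbf C(X)$ over $\mathbf C(Y)$ that gives the $x_i$ positive, $\mathbf Q$-linearly independent values. It is $G_0$-invariant, and its residue field is $\mathbf C(Y)$ with the trivial action. Its centre on $W_l$ dominates $\overline Y\times\{0\}$. So this centre is birational to $Y$ and is fixed pointwise. Thus the rationally connected threefold $Y$ is ruled, hence rational. This contradiction proves the claim.

**Example 1.3.** Let $P$ be the Picard lattice of a del Pezzo surface of degree at most 4. Let $\Lambda=K^\perp$ be its root lattice, of type $D_5$, $E_6$, $E_7$ or $E_8$, and let $\Gamma$ be the Weyl group. For instance, a general hypersurface of bidegree $(d,3)$ in $\mathbf P^1\times\mathbf P^3$ has monodromy $\Gamma=W(E_6)$ and $32d$ nodal fibres. Theorem C applies to it when $32d\ge r(m)$.

**Claim 1.3.1.** *The coinvariants $\Lambda_\Gamma$ vanish, and the inclusion $\Lambda\to P$ does not factor through a permutation $\Gamma$-module.*

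For each root $\alpha$ there is a root $\alpha'$ with $\alpha\cdot\alpha'=1$. Then $\alpha=s_\alpha(\alpha')-\alpha'$, so $\Lambda_\Gamma=0$.

Let $\Lambda_0$ be a sublattice of type $D_4$ spanned by four simple roots. Its Weyl group contains the involution $\iota$ that equals $-1$ on $\Lambda_0$ and $+1$ on $\Lambda_0^\perp$. Since $\Lambda_0$ is primitive in the unimodular lattice $P$, orthogonal projection maps $P$ onto the dual lattice $\Lambda_0^*$. Hence
$$H^1(\langle\iota\rangle,P)=\Lambda_0/2\Lambda_0^*.$$
This group has order 4, and all its classes come from $H^1(\langle\iota\rangle,\Lambda)$. A permutation module has trivial $H^1$, so the claim follows.

## Section 2. Proofs of Theorems

We first state three theorems on fibrations. Theorems 2.2 and 2.3 are obtained by iterating Theorem 2.1. Theorems A and B will be deduced from Theorem 2.2, and Theorem C from Theorem 2.3.

Let $k$ be a field of characteristic zero. Varieties are geometrically integral. A *fibration* $S\dashrightarrow T$ is a dominant rational map such that $k(T)$ is algebraically closed in $k(S)$; we take $T$ projective. It is an *RC fibration* if the smooth projective models of its geometric generic fibre are rationally connected. Composites of RC fibrations are RC [GHS]. Once $S\dashrightarrow T$ is fixed, another fibration $S\dashrightarrow R$ is *transverse* if $k(T)\not\subset k(R)$. For example, the map to a point is transverse when $\dim T>0$.

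Let $v$ be a divisorial valuation of $k(T)$. A *split extension* of $v$ is a divisorial valuation $w$ of $k(S)$ above $v$, with ramification index 1, such that the residue field $\kappa(v)$ is algebraically closed in $\kappa(w)$. This notion is transitive. A Brauer class ramified at $v$ remains ramified at every split extension. So if the class dies in $k(S)$, then $v$ has no split extension.

A *marking* of $S$ is a set of divisorial valuations of $k(S)$ that contains only finitely many prime divisors of each normal model $W$. We write $\Delta_W$ for the sum of these divisors. We use the same notation on normal models of a generic fibre. A fibration $S\dashrightarrow R$ has *size at most $c$* if it is RC and its generic fibre has a smooth projective model $V\subset\mathbf P^q_{k(R)}$ such that $\Delta_V$ has simple normal crossings (snc), $\deg V\le c$ and $\deg\Delta_V\le c$.

A collection of projective varieties, closed subsets and rational maps, over varying fields, is *bounded* if each member is defined over its own field by polynomials of bounded degree in a bounded number of variables. Maps are identified with their graphs. Varieties of bounded dimension and degree are bounded.

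A bounded collection is parametrized by a scheme of finite type over $\mathbf Q$. By Noetherian induction, a construction gives bounded results if it can be made at the generic point of any integral subscheme and extends over a dense open subset. We call this argument *spreading out*. It applies, for example, to log resolutions.

**Theorem 2.1.** *Given $n$ and $c$, there is a rational number $\delta_0\in(0,1/2]$ such that the following holds for every rational $\delta\in(0,\delta_0]$. Let $f:S\dashrightarrow T$ be a fibration over $k$ with $\dim S\le n$. Suppose that $S$ is marked and has a transverse fibration of size at most $c$. Call a smooth projective model $W$ of $S$ admissible if $f$ is a morphism on $W$ and $\Delta_W$ is snc.*

(1) *For some admissible $W$, the divisor $K_W+\delta\Delta_W$ is not pseudo-effective.*

(2) *Suppose that $\dim S>\dim T$ and that, for every admissible $W$, the divisor $K_W+\delta\Delta_W$ is not pseudo-effective on the generic fibre of $f$. Then there are RC fibrations $S\dashrightarrow S_1\dashrightarrow R_1$ with*
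$$\dim S_1<\dim S,\qquad k(T)\subset k(S_1),\qquad k(T)\not\subset k(R_1).$$
*Moreover, the generic fibres of $S$ and $S_1$ over $R_1$ have projective models $V_1$ and $Z_1$ such that $V_1$ is smooth, $V_1\to Z_1$ is a morphism, and $(V_1,\Delta_{V_1},V_1\to Z_1)$ is bounded in terms of $n,c,\delta$.*

**Theorem 2.2.** *Given $n$ and $c$, there is a rational number $\epsilon(n,c)\in(0,1/2]$ with the following property. Let $X\dashrightarrow T$ be an RC fibration over $k$, with $\dim X\le n$ and $T$ smooth. Let $\Delta\subset T$ be a reduced snc divisor none of whose components has a split extension to $k(X)$. Suppose that $X$ has a transverse RC fibration whose generic fibre has birational degree at most $c$. Then $K_T+\epsilon(n,c)\Delta$ is not pseudo-effective.*

**Theorem 2.3.** *Given $n$ and $c$, there is a number $r$ with the following property. Let $X\dashrightarrow T=\mathbf P^1$ be an RC fibration over $\mathbf C$ with $\dim X\le n$. Assume that its generic fibre has a smooth projective model $X_\xi$ of degree at most $c$. Let $P$ be the geometric Picard lattice of $X_\xi$, and $\Gamma\subset\mathrm{Aut}(P)$ the monodromy group. Let $N\subset\Gamma$ be generated by the conjugacy classes that occur as local monodromy at $r$ or more points of $T$.*

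*Suppose that $X$ has a transverse RC fibration whose generic fibre has birational degree at most $c$. Then for every $\Gamma$-submodule $\Lambda\subset P$ with $\Lambda_N=0$, the inclusion $\Lambda\to P$ factors through a permutation $\Gamma$-module.*

We shall use Birkar's theorem [B2, Theorem 1.1]. Fix $n$ and $\gamma>0$. Over algebraically closed fields, consider the projective varieties $V$ of dimension at most $n$ that carry a boundary $\Theta$ with $(V,\Theta)$ $\gamma$-lc and $-(K_V+\Theta)$ nef and big. These varieties are bounded. In particular, on $\frac12$-lc Fano varieties of dimension at most $n$, a fixed multiple of $-K$ is very ample of bounded degree; see [B1] for the bound on the Cartier index. This last assertion holds over any $k$.

For a $\mathbf Q$-divisor $D$, let $k(D)$ be the field generated by the ratios of sections of $lD$, for all sufficiently divisible $l$.

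**Lemma 2.4.** *Let $W$ be smooth and projective over $k$. Let $B$ be a $\mathbf Q$-divisor with snc support and coefficients in $[0,1/2]$. Let $H$ and $A$ be semiample $\mathbf Q$-divisors, with $H$ big. Put $D=K_W+B+H$.*

(1) *The least $s\ge0$ for which $K_W+B+sH$ is pseudo-effective is rational. So is the least $t\ge0$ for which $D+tA$ is pseudo-effective, if there is one.*

(2) *Suppose that $D$ is pseudo-effective. There is a birational contraction $W\dashrightarrow W'$ over $k$, onto a normal projective variety, such that $K_{W'}$ and the transforms $B',H',A'$ are $\mathbf Q$-Cartier and the following holds for all small rational $\eta\ge0$. The divisor $D'+\eta A'$ is semiample. On a common resolution, the pull-back of $D+\eta A$ exceeds that of $D'+\eta A'$ by an effective divisor exceptional over $W'$.*

(3) *In (2), the generic fibre $V$ of the contraction defined by $D'+\eta A'$ carries a big effective $\mathbf Q$-Cartier divisor $M$ such that $(V,B'|_V+M)$ is $\frac12$-lc and $K_V+B'|_V+M\sim_{\mathbf Q}0$. It is rationally connected.*

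*Proof.* Work first over $\bar k$. Semiample divisors have general representatives with small coefficients, and $H$ is $\mathbf Q$-linearly equivalent to an ample divisor plus an effective one. Thus the divisors in question are adjoint divisors of klt pairs with an ample summand in the boundary. By [BCHM, Corollary 1.1.5], in a rational polytope of such pairs with a fixed ample summand, the pseudo-effective locus is a finite union of rational polytopes. On each of these there is a common weak log canonical model. On that model the adjoint divisors are semiample, by the base point free theorem. This gives (1).

For (2), apply this to $D+\eta A+\theta H+\theta'B$, with $(\eta,\theta,\theta')$ in a small cube $[0,b]^3$. One of the three-dimensional polytopes contains an initial segment of the $\eta$-axis. Take its model and contract it by the big semiample divisor at an interior rational point. Call the result $W'$. The divisors at all rational points of the polytope are semiample and trivial on the contracted curves, so they descend to $W'$. This gives the stated properties. Moreover $W'$ is the Proj of the section ring of a divisor on $W$, so it is defined over $k$.

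For (3), choose a general representative of $H+\eta A$ whose sum with $B$ has snc support and coefficients at most $1/2$. The resulting pair is $\frac12$-lc, and by (2) so is its transform on $W'$. Restrict it to $V$. Now write $M$ as ample plus effective, and replace a small fraction of $M$ by the same fraction of the effective part. This gives a $\frac13$-lc log Fano pair on $V$. So $V$ is rationally connected by [Zq]. ∎

**Lemma 2.5.** *Let $V$ be a normal projective variety over $k$ of dimension $d\le n$. Let $\Delta$ be a reduced divisor and $M$ a big effective $\mathbf Q$-divisor, with $K_V,\Delta,M$ all $\mathbf Q$-Cartier. Suppose that $(V,\delta\Delta+M)$ is $\frac12$-lc and $K_V+\delta\Delta+M\sim_{\mathbf Q}0$, where $\delta>0$. For every contraction $\pi:V\to Z$ there is a birational model $Z_1$ of $Z$ such that $(V,\Delta,V\dashrightarrow Z_1)$ is bounded in terms of $n$ and $\delta$.*

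*Proof.* As above, $V$ carries a $\frac13$-lc log Fano pair. Hence $V_{\bar k}$ has a very ample divisor $L$ with $L^d$ bounded. The birational contraction of $V$ onto its anticanonical model is crepant for $(V,\delta\Delta+M)$. That model is therefore a $\frac12$-lc Fano variety. So $\mathrm{vol}(-K_V)$ lies between two positive constants depending only on $n$. The same holds for a general fibre $F$ of $\pi$.

The divisor $K_V+(d+2)L$ is big. For a general $Y\in|L|$, the restriction sequences therefore give
$$\mathrm{vol}(-K_V)-\mathrm{vol}(-K_V-tL)\le dt\,\mathrm{vol}(-K_V|_Y)\le dt\,(d+2)^{d-1}L^d .$$
Hence, for some $t>0$ depending only on $n$,
$$-K_V-tL\ \text{ is big.}\tag{$*$}$$

We may assume that $L$ is defined over $k$. Indeed, $\mathrm{Pic}(V_{\bar k})$ embeds in the Picard group of a bounded rationally connected resolution, so it is a lattice of bounded rank. By Minkowski's theorem, the class of $L$ has boundedly many Galois conjugates. Each satisfies $(*)$. Their sum $L_1$ therefore satisfies $(*)$ with a smaller constant, and so $L_1^d$ is bounded. The obstruction in $\mathrm{Br}(k)$ to descending $L_1$ is killed by $h^0(L_1)\le L_1^d+d$. Replace $L$ by $h^0(L_1)L_1$ and decrease $t$.

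Now $V$ is bounded over $k$. So is $\Delta$, since
$$\delta\,\Delta\cdot L^{d-1}\le-K_V\cdot L^{d-1}\le(d+2)L^d.$$
We may assume that $e=\dim F$ satisfies $0<e<d$. By $(*)$ we have $t^e\,L^e\cdot F\le\mathrm{vol}(-K_F)$, so $F$ has bounded degree.

The fibres of $\pi$ map $Z$ birationally onto a subvariety $Z_1$ of the Chow variety of $e$-cycles of this degree on $V$. We claim that $Z_1$ is a geometric irreducible component. Let $F'$ be a general member of a component containing $Z_1$. It is integral and meets the locus where the fibres of $\pi$ are integral of dimension $e$. For an ample divisor $A$ on $Z$,
$$F'\cdot\pi^*A\cdot L^{e-1}=F\cdot\pi^*A\cdot L^{e-1}=0.$$
Thus $F'$ is contracted to a point and is itself a fibre. This proves the claim.

The Chow variety is bounded, hence so is $Z_1$. The graph of $V\dashrightarrow Z_1$ is a component of the incidence variety in $V\times Z_1$, and is bounded too. ∎

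*Proof of Theorem 2.1.* Let $S\dashrightarrow R$ be the transverse fibration. Let $V\subset\mathbf P^q_{k(R)}$ be the given model of its generic fibre, with hyperplane class $L$. Transversality gives $\dim V>0$. By spreading out, $V$ geometrically contains a free rational curve of bounded degree. Hence there is a rational $\delta_0(n,c)\in(0,1/2]$ such that $K_V+\delta\Delta_V$ is not pseudo-effective for $\delta\le\delta_0$.

Let $\tau>0$ be the least number for which $D_V=K_V+\delta\Delta_V+\tau L$ is pseudo-effective. By Lemma 2.4, $D_V$ defines an RC fibration $V\dashrightarrow Z$ with $\dim Z<\dim V$. This map is bounded in terms of $n,c,\delta$. Indeed, the model, the common resolution and the contraction in Lemma 2.4 spread out. On a dense open set of parameters they still show that $D_V$ is effective and not big, and they still compute its section ring.

Let $\overline V\subset\mathbf P^q\times R$ be the closure of $V$. Choose an admissible model $W$ dominating $\overline V$, and put $B=\delta\Delta_W$. The pair $(V,\delta\Delta_V)$ is canonical. So, on the generic fibre of $W\to R$, the divisor $K_W+B$ is the pull-back of $K_V+\delta\Delta_V$ plus an effective divisor exceptional over $V$. This proves (1).

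For (2), let $H$ be the sum of the pull-backs to $W$ of $\tau\mathcal O_{\mathbf P^q}(1)$ and of a sufficiently ample divisor on $R$. Then $H$ is semiample and big, and $D=K_W+B+H$ is $\mathbf Q$-linearly effective. Restricting sections to the generic fibre over $R$ gives
$$k(D)\subset k(R)(Z).\tag{$**$}$$

Let $A$ be the pull-back of an ample divisor on $T$. Let $\sigma$ be the least number for which $K_W+B+\sigma H$ is pseudo-effective on the generic fibre of $f$. Then $0<\sigma\le1$. By Lemma 2.4, $\sigma$ is rational and this divisor is $\mathbf Q$-linearly effective on that fibre. So there is a least $t_0\ge0$ such that
$$D_0=K_W+B+\sigma H+t_0A$$
is pseudo-effective, and $t_0$ is rational.

Apply Lemma 2.4 (2) to $D_0$ and $A$. Let $W'\to R_2$ and $W'\to S_2$ be the contractions defined by $D_0'$ and by $D_0'+\eta A'$, for small $\eta>0$. The second divisor is the average of the nef divisors $D_0'$ and $D_0'+2\eta A'$. Hence we have RC fibrations $W'\to S_2\to R_2$. Since $D_0$ is $\mathbf Q$-linearly effective, $k(T)\subset k(D_0+\eta A)=k(S_2)$. Since $D_0+\eta A$ is not big on the generic fibre of $f$, we have $\dim S_2<\dim S$.

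Suppose first that $k(T)\not\subset k(R_2)$. Take $S_1=S_2$ and $R_1=R_2$. As $W\dashrightarrow W'$ extracts no divisors, $B'=\delta\Delta_{W'}$. By Lemmas 2.4 (3) and 2.5, the generic fibre of $W'\to R_2$, its marked divisor, and its map to a model of the generic fibre of $S_2\to R_2$ are bounded.

Suppose next that $k(T)\subset k(R_2)$. Let $\widetilde R\to T$ resolve the map $R_2\dashrightarrow T$. On a common resolution, $D_0$ is an effective divisor plus the pull-back of a big divisor on $\widetilde R$, and $A$ is pulled back from $\widetilde R$. So $D_0-\eta'A$ is pseudo-effective for small $\eta'>0$. This forces $t_0=0$. Then $D=D_0+(1-\sigma)H$, and $(**)$ gives
$$k(T)\subset k(D_0)\subset k(D)\subset k(R)(Z).$$
Take $R_1=R$, and let $S_1$ be a variety with function field $k(R)(Z)$.

In both cases, let $V_1$ be a bounded resolution of the graph of the bounded map obtained. Its marked divisors are strict transforms of marked divisors or are exceptional, so $\Delta_{V_1}$ is bounded. ∎

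**Lemma 2.6.** *In Theorem 2.1 (2), give $S_1$ a marking such that every split extension to $k(S)$ of a marked valuation is marked. Then $S_1\dashrightarrow R_1$ has size bounded in terms of $n,c,\delta$.*

*Proof.* By spreading out, there is a smooth dense open set $Z^\circ\subset Z_1$, with bounded complement, over which $V_1\to Z_1$ is smooth with geometrically integral fibres not contained in $\Delta_{V_1}$. The inverse image of a prime divisor of $Z^\circ$ is an unmarked split extension of it. So no prime divisor of $Z^\circ$ is marked. Take a bounded smooth compactification of $Z^\circ$ with snc boundary. Its marked divisor lies in that boundary. ∎

*Proof of Theorem 2.2.* On every intermediate variety $X\dashrightarrow S\dashrightarrow T$, mark the split extensions of the components of $\Delta$. Nothing is marked on $X$, so $X$ has a transverse fibration of bounded size.

No marked divisor dominates $T$, and $S\dashrightarrow T$ is an RC fibration. Hence the hypothesis of Theorem 2.1 (2) holds whenever $\dim S>\dim T$. Apply that theorem with $\delta=\delta_0$, then apply Lemma 2.6, and repeat. After at most $n$ steps, $T$ itself has a transverse fibration of size bounded in terms of $n$ and $c$.

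Theorem 2.1 (1) now gives $\epsilon=\epsilon(n,c)\le1/2$ and a smooth model $W\to T$ such that $K_W+\epsilon\Delta_W$ is not pseudo-effective. Here $\Delta_W$ is the strict transform of $\Delta$. Since $(T,\epsilon\Delta)$ is canonical, $K_T+\epsilon\Delta$ is not pseudo-effective either. ∎

*Proof of Theorem 2.3.* Put $K=\mathbf C(T)$ and write $\Gamma=\mathrm{Gal}(K'/K)$. The rank of $P$ is bounded, and hence so is $|\Gamma|$. By Tsen's theorem, $P=\mathrm{Pic}(X_\xi\otimes K')$.

If $N$ acts trivially on a torsion-free $\Gamma$-module $\Pi$, then
$$\mathrm{Hom}_\Gamma(\Lambda,\Pi)=0,\qquad \mathrm{Ext}^1_\Gamma(\Lambda,\Pi)=0.\tag{$\dagger$}$$
Both follow from $\Lambda_N=0$, since the Ext group is a quotient of $\mathrm{Hom}_\Gamma(\Lambda,\Pi\otimes\mathbf Q/\mathbf Z)$.

For an intermediate variety $X\dashrightarrow S\dashrightarrow T$, the ring $\mathbf C(S)\otimes_KK'$ is a field. Put
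$$U(S)=(\mathbf C(S)\otimes_KK')^*/K'^*.$$
Let $v$ be a divisorial valuation of $\mathbf C(S)$ trivial on $K$, and let $\Pi_v$ be the permutation module on its extensions to this field. Taking orders gives a map $U(S)\to\Pi_v$. A class $\beta\in\mathrm{Ext}^1_\Gamma(\Lambda,U(S))$ thus has a *residue* in $\mathrm{Ext}^1_\Gamma(\Lambda,\Pi_v)$.

Mark those $v$ at which the residue is non-zero. This is a marking, because a cocycle for $\beta$ involves only finitely many functions. If $w$ is a split extension of $v$, then $\Pi_w=\Pi_v$ compatibly with the order maps. Hence the pull-back of $\beta$ has the same residue at $w$ as $\beta$ has at $v$.

Let $\beta_X$ be the class obtained by restricting to $\Lambda$ the extension
$$0\to U(X)\to\mathrm{Div}(X_\xi\otimes K')\to P\to0.$$
The middle term is a permutation module, so it suffices to prove $\beta_X=0$. Every order map on $U(X)$ extends to the middle term, by pull-back of Cartier divisors. So $\beta_X$ has no non-zero residue, and $X$ has a transverse fibration of bounded size.

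Suppose inductively that we have an RC fibration $X\dashrightarrow S$ over $T$ and a class $\beta$ on $S$ pulling back to $\beta_X$. Suppose also that $S$, marked by $\beta$, has a transverse fibration of bounded size. If $\dim S=1$, then $U(S)=0$ and we are done.

Otherwise let $W$ be an admissible model of $S$, with generic fibre $W_\xi$ over $T$. No marked divisor has a split extension to $\mathbf C(X)$. Apply Theorem 2.2 over the field $K$ to $X_\xi\dashrightarrow W_\xi$, using the map from $X_\xi$ to a point as the transverse fibration. It shows that $K_W+\delta\Delta_W$ is not pseudo-effective on $W_\xi$ for $\delta\le\epsilon(n,c)$. So Theorem 2.1 (2) applies over $\mathbf C$, with $\delta=\min\{\delta_0,\epsilon(n,c)\}$. We obtain $S\dashrightarrow S_1\dashrightarrow R_1$ and a bounded morphism $V_1\to Z_1$.

Let $\Phi$ be its generic fibre. It is a smooth projective rationally connected variety over $\mathbf C(S_1)$. Put $\Phi'=\Phi\otimes_KK'$.

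**Claim 2.3.1.** *If $r$ is large in terms of $n$ and $c$, then $N$ acts trivially on $\mathrm{Pic}(\Phi')$, and on $\Pi_v$ for every marked prime divisor $v$ of $\Phi$.*

Let $\Omega$ be an algebraic closure of $\mathbf C(R_1)$. There is a bounded smooth projective variety $\widetilde Z$, generically finite over $Z_1\otimes\Omega$, such that the absolute Galois group of $\Omega(\widetilde Z)$ acts trivially on the geometric Picard group of $\Phi$ and on the geometric components of $\Delta_\Phi$. To see this, spread out $(V_1,\Delta_{V_1})\to Z_1$ over an integral parameter scheme. Over a dense open subset of the total base, the Picard groups of the rationally connected fibres form a local system with finite monodromy. So do the sets of components of the divisor. One finite étale cover trivializes both. Restrict this cover to the individual bases and use Noetherian induction.

Put $K_1=K'\cap\Omega(\widetilde Z)$, inside an algebraic closure of $\mathbf C(S_1)$. Then $\mathrm{Gal}(K'/K_1)$ acts trivially on the modules in the claim. Let $T_1\to T$ be the cover with function field $K_1$.

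The field $\mathbf C(R_1)$ is algebraically closed in $\mathbf C(S_1)$ and does not contain $K$. So $\widetilde Z\dashrightarrow T_1\otimes\Omega$ is non-constant. The genus of $T_1$ is therefore at most $h^{1,0}(\widetilde Z)$, which is bounded. By the Hurwitz formula and the bound on $|\Gamma|$, the cover $T_1\to T$ has boundedly many branch points. Choose $r$ above this bound. Then each conjugacy class in the definition of $N$ acts trivially on $\Gamma/\mathrm{Gal}(K'/K_1)$. Thus $N\subset\mathrm{Gal}(K'/K_1)$, which proves the claim.

Now consider the exact sequence
$$0\to U(S)/U(S_1)\to\mathrm{Div}(\Phi')\to\mathrm{Pic}(\Phi')\to0.$$
By the claim and $(\dagger)$, it gives an injection
$$\mathrm{Ext}^1_\Gamma(\Lambda,U(S)/U(S_1))\hookrightarrow\bigoplus_v\mathrm{Ext}^1_\Gamma(\Lambda,\Pi_v),$$
where $v$ runs over the prime divisors of $\Phi$. The image of $\beta$ vanishes at unmarked $v$ by definition. It vanishes at marked $v$ by the claim and $(\dagger)$. Hence $\beta$ comes from a class $\beta_1\in\mathrm{Ext}^1_\Gamma(\Lambda,U(S_1))$.

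Mark $S_1$ by $\beta_1$. By Lemma 2.6, the transverse fibration $S_1\dashrightarrow R_1$ has bounded size, and the induction continues. There are at most $n$ steps, and none of the bounds depends on $r$. So one choice of $r$ serves for all of them. ∎

*Proof of Theorem C.* Put $X=Y\times\mathbf P^m$ and $n=m+3$. Choose $c$ bounding the degrees of suitable pluri-anticanonical embeddings of all terminal Fano varieties of dimension at most $n$. The generic fibre of $f:X\to\mathbf P^1$ is one of them. Let $r(m)$ be the number $r$ of Theorem 2.3.

By the Picard–Lefschetz formula, the local monodromy at a nodal fibre is a reflection. The reflections form one conjugacy class and generate $\Gamma$, so $N=\Gamma$. The geometric Picard lattice of the generic fibre of $f$ is the direct sum of $\mathbf Z$ and the lattice of Example 1.3. By Claim 1.3.1 and Theorem 2.3, $X$ has no transverse RC fibration whose generic fibre has birational degree at most $c$.

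Applied to the map to a point, this gives (1). Applied to $f\circ\varphi$ for $\varphi\in\mathrm{Bir}(X)$, it gives $\mathbf C(\mathbf P^1)\subset\varphi^*\mathbf C(\mathbf P^1)$. The same holds for $\varphi^{-1}$, and (2) follows. ∎

We return to finite groups. A group $G$ acting on a function field $E$ over $\mathbf C$ *splits off a variable* if $E=E'(x)$, where $E'$ is a $G$-stable subfield and $x$ is semi-invariant and transcendental over $E'$.

**Lemma 2.7.** *Given $n$ and a rational $\epsilon\in(0,1/2]$, there is a number $p_1$ with the following property. Let $G$ be a finite abelian group such that all prime factors of $|G|$ exceed $p_1$. Let it act faithfully on a smooth projective rationally connected variety $W$, with $1\le\dim W\le n$. Let $\Delta$ be an invariant reduced snc divisor, possibly zero, such that $K_W+\epsilon\Delta$ is not pseudo-effective. Then one of the following holds.*

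(i) *There is an equivariant RC fibration $W\dashrightarrow S$, with $\dim S<\dim W$, such that $G$ acts faithfully on $S$.*

(ii) *$G$ splits off a variable, $\mathbf C(W)=E'(x)$, and every closed point of $\mathrm{Spec}\,E'[x,x^{-1}]$ corresponds to a prime divisor of $W$ not contained in $\Delta$.*

*Moreover, $\mathrm{rank}\,G\le\dim W$.*

*Proof.* The equivariant minimal model program ([BCHM], [Pr]) for $K_W+\epsilon\Delta$ ends with a $G$-Mori fibre space $W'\to S$. Let $F$ be its generic fibre and $\Delta_F$ the transform of $\Delta$ on $F$. The invariant relative Picard number is 1, so $\Delta_F$ is nef. Hence $F$ is a $\frac12$-lc Fano variety. A fixed multiple of $-K_F$ embeds $F$ in $\mathbf P^q_{\mathbf C(S)}$ with bounded degree. Since $-K_F-\epsilon\Delta_F$ is ample, $\Delta_F$ is bounded too.

The sections of this multiple of $-K_F$ are spanned by $G$-eigenvectors, because $G$ is finite abelian and acts $\mathbf C$-linearly. So we can choose semi-invariant homogeneous coordinates.

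If (i) fails, the kernel $G_0$ of the action on $S$ has order greater than $p_1$. It lies in the stabilizer $J$ of $(F,\Delta_F)$ in the diagonal torus of $\mathrm{PGL}_{q+1}$. The group $J$ is defined by equations of bounded degree, so it has boundedly many components. For large $p_1$ it therefore contains a one-dimensional subtorus.

Choose monomial coordinates $x,y_2,\dots,y_q$ on the open torus of $\mathbf P^q$ such that this subtorus scales only $x$. The intersection of $F$ with the open torus is then $\mathbf G_m\times F_0$, and no component of $\Delta_F$ dominates $F_0$. The function field $E'=\mathbf C(S)(y_2,\dots,y_q)$ of $F_0$ is $G$-stable. As $W\dashrightarrow W'$ extracts no divisors, (ii) holds.

For the last assertion, take $\Delta=0$ and use induction on the dimension. In case (ii), the kernel of the action on $E'$ is cyclic, so the rank drops by at most one. ∎

**Lemma 2.8.** *Let $E$ be the function field of a conic $Q$ over $L(t)$, where $L$ is a function field over $\mathbf C$. Let a finite abelian group $G$ of odd order act on $E$, preserving $L$, with $t$ semi-invariant and with faithful action on $L(t)$. Suppose that the Brauer class of $Q$ is unramified on $\mathrm{Spec}\,L[t,t^{-1}]$. Then $G$ splits off a variable from $E$.*

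*Proof.* Let $m$ be the order of the kernel of the action on $L$, and put $L_0=L^G$. By Hilbert's Theorem 90 there is $e\in L^*$ such that $s=et^m$ is invariant. Then $L(t)^G=L_0(s)$. By Galois descent, $E^G$ is the function field of a conic $Q_0$ over $L_0(s)$, and $E=E^G\otimes_{L_0(s)}L(t)$.

The extension $L_0[s^{\pm1}]\subset L[t^{\pm1}]$ is étale and Galois of odd degree. Hence the class of $Q_0$ is unramified on $\mathrm{Spec}\,L_0[s^{\pm1}]$.

Over $L_0((s))$, this class has the form $(a,bs^i)$, with $a,b\in L_0^*$ and $i\in\{0,1\}$. Here we use the identity $(as,bs)=(-ab,bs)$. The difference $[Q_0]-(a,bs^i)$ is unramified on the whole affine line. By Faddeev's exact sequence [GS, §6.4] it comes from $\mathrm{Br}(L_0)$. It vanishes over $L_0((s))$, so it is zero. A conic is determined by its Brauer class, and therefore
$$E=L(t,y,z),\qquad y^2-az^2=b\,(et^m)^i,$$
with $y$ and $z$ invariant.

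If $i=0$, take $E'=L(y,z)$ and $x=t$. If $i=1$, put $y_1=y\,t^{(1-m)/2}$ and $z_1=z\,t^{(1-m)/2}$. These are semi-invariant, and $t=(y_1^2-az_1^2)/(be)$. So $E=L(y_1,z_1)$, and we take $E'=L(y_1)$ and $x=z_1$. ∎

*Proof of Theorems A and B.* Let $\epsilon=\epsilon(n,c)$ be as in Theorem 2.2, and let $p_1$ be as in Lemma 2.7. By [PS] and [B2], every finite subgroup of $\mathrm{Bir}(X)$ has a normal abelian subgroup of index at most a constant $j(n)$. Put $p_0=\max\{2,p_1,j(n)\}$. Then the group $G$ in Theorem A (1) is abelian of odd order.

Write $\mathbf C(X)=E(x_1,\dots,x_{n-d})$, with $E$ a $G$-stable subfield of transcendence degree $d$, with the $x_i$ semi-invariant, and with $d$ as small as possible. Then $G$ does not split off a variable from $E$. Let $\overline G$ be the image of $G$ in $\mathrm{Aut}(E)$. The kernel embeds in $(\mathbf C^*)^{n-d}$, so $\mathrm{rank}\,\overline G\ge d-1$.

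We must show that $d=0$. A subgroup of odd order of $\mathrm{PGL}_2(\mathbf C)$ is diagonalizable, so $d\ne1$. Suppose that $d\ge2$.

Apply Lemma 2.7, with $\Delta=0$, to a smooth projective equivariant model $Y$ of $E$. Case (ii) is excluded by the choice of $d$. So there is an equivariant RC fibration $Y\dashrightarrow T$ such that $\overline G$ acts faithfully on $T$, and
$$d-1\le\mathrm{rank}\,\overline G\le\dim T<d.$$
Thus $\mathrm{rank}\,\overline G=\dim T=d-1$, and $E$ is the function field of a conic $Q$ over $\mathbf C(T)$. By equivariant resolution, we may assume that $T$ is smooth and that the ramification divisor $\Delta$ of $[Q]$ is snc.

The class $[Q]$ dies in $\mathbf C(X)$, so no component of $\Delta$ has a split extension to $\mathbf C(X)$. The map $X\dashrightarrow T$ is an RC fibration, and the map from $X$ to a point is transverse to it. By Theorem 2.2, $K_T+\epsilon\Delta$ is not pseudo-effective.

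We can therefore apply Lemma 2.7 to $(T,\Delta)$. Case (i) is excluded because $\mathrm{rank}\,\overline G=\dim T$. Hence $\mathbf C(T)=L(t)$, where $L$ is stable, $t$ is semi-invariant, and $[Q]$ is unramified on $\mathrm{Spec}\,L[t,t^{-1}]$. By Lemma 2.8, $\overline G$ splits off a variable from $E$. This contradiction proves Theorem A (1).

By (1), a subgroup $(\mathbf Z/p)^{n-1}$ of $\mathrm{Cr}_n(\mathbf C)$ with $p>p_0(n,1)$ is conjugate to a hyperplane in $\mu_p^n$. The monomial transformations in $\mathrm{SL}_n(\mathbf Z)$ permute these hyperplanes transitively. This proves (2), and (3) is Claim 1.2.1.

In Theorem B, the implications (1) ⇒ (3) ⇒ (2) are clear, and (2) ⇒ (1) follows from Theorem A (1). ∎
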